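# Polarizable Carnot groups are of Heisenberg type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Balogh–Tyson conjecture: every nonabelian polarizable Carnot group has step two and is of Heisenberg type. This follows from a stronger theorem that makes no reference to the sub-Laplacian. If a Carnot group of any step carries a smooth ∞-harmonic gauge, then it is Euclidean or of Heisenberg type, and the gauge is a multiple of the Euclidean norm or of Kaplan's norm.

## 1. Introduction

A *Carnot group* is a connected, simply connected Lie group $\mathbb G$ with stratified Lie algebra $\mathfrak g=V_1\oplus\dots\oplus V_\kappa$ and a fixed inner product on $V_1$. We assume $m=\dim V_1\ge2$, which excludes only $\mathbb R$. We identify $\mathbb G$ with $\mathfrak g$ by the exponential map and write $x=x(g)$ for the $V_1$-component of $g$. The dilation $\delta_\lambda$ acts on $V_j$ as $\lambda^j$, and $Q=\sum_j j\dim V_j$. Unless stated otherwise, homogeneity refers to these dilations.

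Let $X_1,\dots,X_m$ be an orthonormal basis of $V_1$, viewed as left-invariant vector fields. Put
$$\nabla f=\sum_i (X_if)X_i,\qquad \mathcal Lf=\sum_i X_i^2f,\qquad \mathcal L_\infty f=\tfrac12\langle\nabla|\nabla f|^2,\nabla f\rangle,$$
and $\mathcal L_pf=\sum_i X_i(|\nabla f|^{p-2}X_if)$ for $1<p<\infty$.

A *gauge* is a positive, $C^\infty$, $1$-homogeneous function $N$ on $\mathbb G\setminus\{0\}$, extended by $N(0)=0$. No symmetry or triangle inequality is assumed. A gauge is *∞-harmonic* if $\mathcal L_\infty N=0$ on $\mathbb G\setminus\{0\}$.

For $Q\ge3$, the operator $-\mathcal L$ has a unique fundamental solution $\Gamma$ that is homogeneous of degree $2-Q$, and $\Gamma^{1/(2-Q)}$ is a gauge ([Fo], [BLU, Ch. 5]). We call it *Folland's gauge*. Following Balogh and Tyson [BT], $\mathbb G$ is *polarizable* if Folland's gauge is ∞-harmonic. In polarizable groups one has horizontal polar coordinates, explicit capacities of rings, and explicit fundamental solutions of every $\mathcal L_p$.

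In step two we write $g=(x,t)\in V_1\times V_2$. For $\tau\in V_2^*$, define the skew-symmetric map $J_\tau$ on $V_1$ by
$$\langle J_\tau x,y\rangle=\tau([x,y]).$$
The group is of *Heisenberg type* (*H-type*) if $V_2$ has an inner product for which $J_\tau^2=-|\tau|^2\,\mathrm{Id}$ for all $\tau$. *Kaplan's gauge* is then $(|x|^4+16|t|^2)^{1/4}$.

### Previous results

Kaplan [K] showed that in an H-type group Folland's gauge is a multiple of Kaplan's. The same gauge gives the fundamental solution of every $\mathcal L_p$ ([CDG], and [HH] for $p=Q$).

Balogh and Tyson [BT] showed in 2002 that H-type groups are polarizable and that a certain anisotropic Heisenberg group is not. They conjectured that H-type groups are the only nonabelian examples; see [T1, Conjecture 5.2]. Equivalent forms of polarizability were found by D'Ambrosio [D, Proposition 3.11] and Tyson [T2]. The polarizable groups in [B] are obtained by a change of metric that makes them H-type.

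Towards the conjecture, Tyson [T1] proved that a step-two group is H-type if the particular function $(|x|^4+16|t|^2)^{(2-Q)/4}$ is $\mathcal L$-harmonic off the origin. He also proposed an approach to the step-two case through a numerical invariant, developed further by Nalon and Tyson [NT]. To our knowledge the conjecture has remained open in step two, and it was not known whether a polarizable group can have higher step.

### New results

**Theorem 1.** *Let $\mathbb G$ be a Carnot group of any step, and let $N$ be an ∞-harmonic gauge on $\mathbb G$. Then, for some $c>0$, either*

1. *$\mathbb G$ is abelian and $N=c|x|$, or*
2. *$\mathbb G$ is of H-type and $N=c(|x|^4+16|t|^2)^{1/4}$.*

For a gauge $N$, put $N_p=N^{(p-Q)/(p-1)}$ if $p\neq Q$, and $N_Q=\log N$.

**Corollary 2.** *For a Carnot group with $Q\ge3$, the following are equivalent.*

- (a) *$\mathbb G$ is abelian or of H-type.*
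- (b) *$\mathbb G$ is polarizable.*
- (c) *$\mathbb G$ has an ∞-harmonic gauge.*
- (d) *$\mathbb G$ has a gauge $N$ such that $\mathcal L_pN_p=0$ weakly on $\mathbb G\setminus\{0\}$ for two distinct values $p\in(1,\infty)$.*
- (e) *$\mathbb G$ admits horizontal polar coordinates with respect to Folland's gauge, in the sense of [T2].*

The implication (b)⇒(a) is the Balogh–Tyson conjecture.

The proof of Theorem 1 has three parts.

- We compare the gradient flow of $N$ with the dilation flow. The equilibria of their difference have no stable or unstable directions. This forces step at most two and determines the Hessian of $N$ along $V_1$ (Sections 2 and 3).
- Each eigenplane of each $J_\tau$ generates a three-dimensional Heisenberg subgroup. Along it the linearized equation is a heat equation, and a uniqueness argument determines $N$ there (Section 4).
- The resulting values of $N$ on the centre are compatible only if the group is H-type (Section 5).

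Section 6 shows that the quantitative conjecture proposed in [T1] as a route to the problem is false.

## 2. Reduction to step two

Until Theorem 1 is proved, $N$ is an ∞-harmonic gauge and $\psi=|\nabla N|^2$. The function $\psi$ is $0$-homogeneous, so it attains its maximum. The maximum is positive because the $X_i$ generate $\mathfrak g$ and $N$ is not constant. We multiply $N$ by a constant so that
$$\max\psi=1 .$$
Horizontal vectors are identified with elements of $V_1$ by left translation. Thus a horizontal curve satisfies $(x\circ\gamma)'=\gamma'$.

The equation $\mathcal L_\infty N=0$ says that $\psi$ is constant along integral curves of $\nabla N$, an observation going back to Aronsson [A]. Suppose $\psi(g)=c^2$ with $c>0$, and let $\gamma$ be the maximal solution of
$$\gamma'=c^{-2}\nabla N(\gamma),\qquad \gamma(N(g))=g.$$
Then $\psi(\gamma(s))=c^2$, $N(\gamma(s))=s$ and $|\gamma'|=1/c$. The sets $\{a\le N\le b\}$ are compact, so $\gamma$ is defined on $(0,\infty)$, and $\gamma(s)\to0$ as $s\to0$. We call $\gamma$ the *gradient line* through $g$.

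**Lemma 3.** *We have $\{\psi=1\}=V_1\setminus\{0\}$. Moreover $N\ge|x|$ on $\mathbb G$, and on $V_1\setminus\{0\}$ we have $N=|x|$ and $\nabla N=x/|x|$.*

*Proof.* Suppose $\psi(g)=1$, and let $\gamma$ be the gradient line through $g$. Since $\psi$ is maximal along $\gamma$, we have $d\psi=0$ there. For $\xi\in\mathfrak g$, let $\tilde\xi$ be the corresponding right-invariant field. It commutes with every $X_i$, so
$$\frac d{ds}(\tilde\xi N)(\gamma(s))=\sum_i (X_iN)(X_i\tilde\xi N)=\tfrac12\tilde\xi\psi=0 .$$
If $\xi\in V_j$, then $\tilde\xi N$ is homogeneous of degree $1-j$, so $|\tilde\xi N(\gamma(s))|\le Cs^{1-j}$. Letting $s\to\infty$ shows that $\tilde\xi N=0$ along $\gamma$ when $j\ge2$. (Compare the blow-down of infinite geodesics in [HL].)

The fields $\tilde\xi$ with $\xi\in V_2\oplus\dots\oplus V_\kappa$ span $\ker dx$, and $X_i-\tilde X_i$ lies in $\ker dx$. Hence $X_iN=\tilde X_iN$ along $\gamma$, and this quantity is constant. So $\gamma'$ is a constant unit vector $\nu\in V_1$, and $\gamma(s)=s\nu$. We have shown that
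$$\psi(g)=1\quad\Longrightarrow\quad g\in V_1\ \text{ and }\ N(g)=|x(g)|. \tag{1}$$

Now fix any unit vector $\nu\in V_1$. Let $g$ maximize $\langle x,\nu\rangle$ on $\{N=1\}$, and write the maximum as $1/c>0$. By homogeneity $N\ge c\langle x,\nu\rangle$ on $\mathbb G$, with equality at $g$. Hence $dN=c\,d\langle x,\nu\rangle$ at $g$, and in particular $\nabla N(g)=c\nu$. The gradient line through $g$ has speed $1/c$, and
$$\frac1c=\langle x(g),\nu\rangle=\int_0^1\langle\gamma',\nu\rangle\,ds .$$
Therefore $\gamma'=\nu/c$ on $(0,1]$, and $g=\nu/c$.

It follows that the Euclidean gradient of $N|_{V_1}$ is radial along the ray through $\nu$. As $\nu$ is arbitrary and $m\ge2$, $N|_{V_1}$ is a constant multiple of $|x|$. By (1) the constant is $1$. Thus $c=1$ for every $\nu$, which gives $N\ge\langle x,\nu\rangle$ and $\nabla N(\nu)=\nu$. Together with (1), this proves the lemma. ∎

Let $Z$ be the generator of the dilations, so that $Zf=df$ for a function $f$ that is homogeneous of degree $d$. On $\mathbb G\setminus\{0\}$ define the vector field
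$$W=N\nabla N-Z .$$
Then $W\psi=0$. By Lemma 3, $W$ vanishes on $V_1\setminus\{0\}$.

**Lemma 4.** *At every point $\nu\in V_1\setminus\{0\}$, all eigenvalues of the linearization $dW_\nu$ have real part zero.*

*Proof.* We use the stable manifold theorem in the following form [Ha, Ch. IX]. If a $C^1$ vector field vanishes at a point and its linearization there has an eigenvalue with nonzero real part, then some nonconstant trajectory converges to that point in forward or backward time.

Along such a trajectory of $W$ the function $\psi$ would be constant, hence equal to $\psi(\nu)=1$. By Lemma 3 the trajectory would lie in $V_1$, where $W$ vanishes. This is a contradiction. ∎

**Proposition 5.** *The group $\mathbb G$ has step at most two, and $[\nu,V_1]=V_2$ for every nonzero $\nu\in V_1$.*

*Proof.* Let $\Lambda$ act on $V_j$ as multiplication by $j$, so that $Z(g)=\Lambda g$. By the Baker–Campbell–Hausdorff formula, the left-invariant field of $y\in\mathfrak g$ has the value $y+\beta(\operatorname{ad}_g)[g,y]$ at $g$, for a fixed polynomial $\beta$. With $y(g)=N\nabla N(g)\in V_1$, this gives
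$$W(g)=y(g)+\beta(\operatorname{ad}_g)[g,y(g)]-\Lambda g .$$
At $g=\nu$ we have $y(\nu)=\nu$, so $[\nu,y(\nu)]=0$. Differentiating,
$$(dW_\nu+\Lambda)\xi=dy_\nu(\xi)+\beta(\operatorname{ad}_\nu)[\nu,\,dy_\nu(\xi)-\xi].$$
The right side lies in the $\Lambda$-invariant subspace
$$\mathfrak h=V_1+[\nu,\mathfrak g]=V_1\oplus[\nu,V_1]\oplus[\nu,V_2]\oplus\cdots .$$
Hence $dW_\nu$ preserves $\mathfrak h$ and induces $-\Lambda$ on $\mathfrak g/\mathfrak h$. All eigenvalues of $-\Lambda$ are negative, so Lemma 4 gives $\mathfrak h=\mathfrak g$. That is,
$$[\nu,V_j]=V_{j+1}\qquad\text{for all } j\ge1\text{ and all nonzero }\nu\in V_1 .$$

Since $[\nu,\nu]=0$, it follows that $\dim V_2\le m-1$. Suppose $V_3\neq0$, and choose a nonzero $\lambda\in V_3^*$. Then $\nu\mapsto\lambda([\nu,\cdot\,])$ is an injective linear map $V_1\to V_2^*$. This gives $m\le\dim V_2$, a contradiction. ∎

This section used only that $N$ is $C^2$ off the origin.

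If $\mathbb G$ is abelian, Lemma 3 proves Theorem 1. From now on $\mathbb G$ has step two.

## 3. Expansion along the horizontal layer

Write $r=|x|$ and $\Omega=\{x\ne0\}$. At $(x,t)$, the horizontal vector $y\in V_1$ has coordinates $(y,\frac12[x,y])$. Therefore
$$\nabla f=\partial_xf+\tfrac12J_{\partial_tf}\,x,\qquad\text{where }\partial_xf\in V_1,\ \ \partial_tf\in V_2^*. \tag{2}$$
Define $M_x:V_2^*\to V_2$ by $M_x\tau=[x,J_\tau x]$, so that
$$\sigma(M_x\tau)=\langle J_\sigma x,J_\tau x\rangle . \tag{3}$$
By Proposition 5, $J_\tau x\ne0$ whenever $\tau$ and $x$ are nonzero. So $M_x$ is symmetric and positive definite for $x\neq0$. Put
$$q(x,t)=(M_x^{-1}t)(t),\qquad u=\tfrac12N^2 .$$
Then $W=\nabla u-Z$ and $\psi=|\nabla u|^2/(2u)$.

We write $O(t^n)$ for a smooth function on $\Omega$ whose derivatives of order less than $n$ vanish on $\{t=0\}$. A smooth vector field lowers this order by at most one. A field tangent to $\{t=0\}$ does not lower it.

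**Lemma 6.** *On $\Omega$,*
$$u=\tfrac12r^2+4q+O(t^3),\qquad \psi=1-8q/r^2+O(t^3).$$
*The $x$-component of $W$ is $O(t)$, and its $t$-component is $O(t^2)$.*

*Proof.* By Lemma 3, $u-\frac12r^2$ is nonnegative and vanishes on $\{t=0\}$. Hence
$$u=\tfrac12r^2+\tfrac12(A_xt)(t)+O(t^3)$$
for a symmetric map $A_x:V_2\to V_2^*$. By (2), $\nabla u=x+\frac12J_{A_xt}\,x+O(t^2)$, so
$$W=\Big(\nabla u-x,\ \tfrac12[x,\nabla u]-2t\Big)=\Big(O(t),\ \big(\tfrac14M_xA_x-2\big)t+O(t^2)\Big).$$
Thus $dW_{(x,0)}$ vanishes on $V_1$ and induces $\frac14M_xA_x-2$ on $\mathfrak g/V_1\cong V_2$. This map is self-adjoint for the inner product defined by $M_x^{-1}$, so it is diagonalizable with real eigenvalues. By Lemma 4 it is zero. Hence $A_x=8M_x^{-1}$, which proves the claims about $u$ and $W$.

The function $q$ has degree $-2$ in $x$ for fixed $t$, so
$$\langle x,\nabla u\rangle=\langle x,\partial_xu\rangle=r^2-8q+O(t^3).$$
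By (3), $|\nabla u-x|^2=16q+O(t^3)$. Therefore
$$|\nabla u|^2=|\nabla u-x|^2+2\langle x,\nabla u\rangle-r^2=r^2+O(t^3).$$
Dividing by $2u$ gives the expansion of $\psi$. ∎

For a smooth, positive, $2$-homogeneous function $U$ on $\Omega$, put
$$\psi_U=\frac{|\nabla U|^2}{2U},\qquad F[U]=\langle\nabla\psi_U,\nabla U\rangle .$$
Both functions are $0$-homogeneous, and our equation is $F[u]=0$. We associate with $U$ two vector fields and a second-order operator:
$$Y=\nabla U,\qquad B=\psi_UY+U\nabla\psi_U,\qquad L=Y^2+B .$$

**Lemma 7.** *For every smooth $0$-homogeneous function $v$ on $\Omega$,*
$$e^{-2v}F[Ue^v]=F[U]+Lv+R, \tag{4}$$
*where $R$ is a finite sum of terms of the forms*
$$a\,(Dv)(D'v)\qquad\text{and}\qquad a\,(Dv)(YD'v). \tag{5}$$
*Here $D,D'$ are smooth vector fields on $\Omega$, and $a$ is a smooth function on $\Omega$ that may depend on $v$ and its derivatives.*

*Proof.* We have $\nabla(Ue^v)=e^v(Y+U\nabla v)$. Hence $\psi_{Ue^v}=e^v(\psi_U+E)$, where $E=Yv+\frac12U|\nabla v|^2$. The left side of (4) therefore equals
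$$\big\langle\nabla(\psi_U+E)+(\psi_U+E)\nabla v,\ Y+U\nabla v\big\rangle .$$
Expanding gives (4) with
$$R=\tfrac12Y\big(U|\nabla v|^2\big)+U\langle\nabla E,\nabla v\rangle+E\,Yv+U(\psi_U+E)|\nabla v|^2 .$$
The first, third and fourth terms are sums of terms (5). So is the second, because
$$X_iE=YX_iv+[X_i,Y]v+\tfrac12(X_iU)|\nabla v|^2+U\sum_j(X_iX_jv)\,X_jv,$$
and the factor $X_iX_jv$ can be absorbed in $a$. ∎

**Lemma 8.** *Let $w$ be smooth and $0$-homogeneous on $\Omega$, with $w=O(t^n)$ for some $n\ge3$. Then*
$$F[ue^w]=-2n\,w+O(t^{n+1}).$$

*Proof.* Apply Lemma 7 with $U=u$. The field $Y=Z+W$ is tangent to $\{t=0\}$. So (5) gives $R=O(t^{2n-2})$, and $2n-2\ge n+1$.

Since $Zw=0$, Lemma 6 gives $Yw=Ww=O(t^{n+1})$. Hence also $Y^2w=O(t^{n+1})$.

The only remaining term is $u\langle\nabla\psi,\nabla w\rangle$. By (2) and Lemma 6,
$$\nabla\psi=-8r^{-2}J_{M_x^{-1}t}\,x+O(t^2),\qquad \nabla w=\tfrac12J_{\partial_tw}\,x+O(t^n).$$
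By (3) and Euler's identity for the leading Taylor term of $w$,
$$u\langle\nabla\psi,\nabla w\rangle=-2(\partial_tw)(t)+O(t^{n+1})=-2n\,w+O(t^{n+1}).\qquad ∎$$

## 4. The gauge on Heisenberg subgroups

**Proposition 9.** *Let $\tau\in V_2^*$, and let $\nu\in V_1$ be a unit vector with $J_\tau^2\nu=-\nu$. Put $P=\operatorname{span}(\nu,J_\tau\nu)$ and $z=M_\nu\tau$. Then*
$$u(x,sz)=\tfrac12\sqrt{|x|^4+16s^2}\qquad\text{for all }x\in P,\ s\ge0 .$$
*In particular $u(0,M_\nu\tau)=2$.*

*Proof.* Write $J=J_\tau$. The vectors $\nu,J\nu$ are orthonormal, $z=[\nu,J\nu]$, and $\tau(z)=1$. For $x\in P$ we have $M_x\tau=[x,Jx]=r^2z$. Let
$$S=(P\setminus\{0\})\times\mathbb Rz\subset\Omega .$$
Since $[P,P]=\mathbb Rz$, a horizontal field whose values on $S$ lie in $P$ is tangent to $S$.

Let $\mathcal I$ be the set of smooth functions $f$ on $\Omega$ such that $f$ and its full differential $df$ vanish at every point of $S$. It has the following properties.

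- It is an ideal, and it contains the product of any two smooth functions vanishing on $S$.
- It is preserved by every smooth field $T$ tangent to $S$, because $DTf=TDf+[D,T]f$ for every field $D$.
- It contains $k(x):=|Jx|^2-r^2=-\langle(J^2+1)x,x\rangle$, because $J^2+1$ is symmetric and vanishes on $P$.

**Step 1: a model solution along $S$.** Define $U>0$ and $\theta\in(-\pi/2,\pi/2)$ on $\Omega$ by
$$r^2+4i\,\tau(t)=2Ue^{i\theta}.$$
We must show that $u=U$ on $S\cap\{\theta\ge0\}$. For the rest of the proof, $Y$, $B$ and $L$ are those associated with this $U$.

Applying $\nabla$ to the defining identity gives $x+iJx=e^{i\theta}(\nabla U+iU\nabla\theta)$. That is,
$$Y=\cos\theta\;x+\sin\theta\;Jx,\qquad U\nabla\theta=\cos\theta\;Jx-\sin\theta\;x .$$
Using $r^2=2U\cos\theta$, we obtain
$$\psi_U=\cos\theta+\frac{k\sin^2\theta}{2U},\qquad Y\theta=\frac{k\sin\theta\cos\theta}{U}. \tag{6}$$
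The field $Y$ is tangent to $S$ and $k\in\mathcal I$, so (6) gives $F[U]=Y\psi_U\in\mathcal I$. At points of $S$, (6) also gives
$$B=\cos\theta\;Y-\sin\theta\;U\nabla\theta=x .$$
Thus $B$ is tangent to $S$ as well, and $L$ preserves $\mathcal I$.

If $f\in\mathcal I$, then $Df$ and $YDf$ vanish on $S$ for every field $D$. So Lemma 7 shows that
$$F[Ue^f]\in\mathcal I\qquad\text{for every $0$-homogeneous }f\in\mathcal I. \tag{7}$$

On $S$ use the coordinates $(r,\theta,\varphi)$, where $x=r(\cos\varphi\;\nu+\sin\varphi\;J\nu)$. There,
$$Y\theta=0,\qquad Y\varphi=\sin\theta,\qquad B\theta=-\sin2\theta,\qquad B\varphi=0 .$$
The restriction to $S$ of a $0$-homogeneous function $f$ depends only on $(\theta,\varphi)$. Hence
$$Lf=\sin^2\theta\;\partial_\varphi^2f-\sin2\theta\;\partial_\theta f\qquad\text{on }S. \tag{8}$$
For $\theta>0$ this is a forward heat operator with time variable $\theta$, degenerate at $\theta=0$.

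**Step 2: agreement to infinite order at $\theta=0$.** Put $v=\log(u/U)$, a smooth $0$-homogeneous function on $\Omega$. We claim that for every $n\ge3$ there is a $0$-homogeneous $v_n\in\mathcal I$ such that
$$v=v_n+O(t^n). \tag{9}$$

By Lemma 6, (9) holds for $n=3$ with
$$v_3=8r^{-4}\big(r^2q-\tau(t)^2\big).$$
To see that $v_3\in\mathcal I$, note that $|Jx|^2q-\tau(t)^2\ge0$ by (3) and the Cauchy–Schwarz inequality. Equality holds on $S$, where $t$ is a multiple of $M_x\tau$. A smooth nonnegative function vanishing on $S$ belongs to $\mathcal I$. Subtracting $kq\in\mathcal I$ gives $v_3\in\mathcal I$.

For the inductive step we correct by a multiple of the error, as in Fefferman's iteration [Fe]. Given $v_n$, set
$$v_{n+1}=v_n+\frac1{2n}F[Ue^{v_n}].$$
This function is $0$-homogeneous, and it lies in $\mathcal I$ by (7). With $w=v_n-v=O(t^n)$ we have $Ue^{v_n}=ue^w$. Lemma 8 gives
$$v_{n+1}-v=w+\frac1{2n}F[ue^w]=O(t^{n+1}),$$
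which proves the claim.

**Step 3: propagation.** Let $D_1,\dots,D_\ell$ be the frame of $T\Omega$ consisting of the fields $rX_i$ and $r^2\partial_{t_j}$, where the $t_j$ are linear coordinates on $V_2$. Put
$$\eta=(D_1v,\dots,D_\ell v).$$
This vector-valued function is $0$-homogeneous. It includes the derivatives of $v$ transverse to $S$.

Fix $\theta_1\in(0,\pi/2)$, and consider the compact set $K=S\cap\{r=1,\ 0\le\theta\le\theta_1\}$. Call a function *controlled* if its absolute value on $K$ is at most $C(|\eta|+|Y\eta|)$ for some constant $C$. For every smooth field $D$, both $Dv$ and $YDv$ are controlled, as one sees by expanding $D$ in the frame.

Since $F[Ue^v]=F[u]=0$, equation (4) reads $Lv=-F[U]-R$ on all of $\Omega$. Applying $D_j$ gives
$$L(D_jv)=[L,D_j]v-D_jF[U]-D_jR .$$
We check that each term on the right is controlled.

- The first is controlled because $[L,D_j]=2Y[Y,D_j]-[Y,[Y,D_j]]+[B,D_j]$.
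- The second vanishes on $S$, because $F[U]\in\mathcal I$.
- For the third, each term (5) of $R$ has two controlled factors. After applying the product rule, every resulting term retains at least one of them. The other factors are smooth, hence bounded on $K$.

Thus $|L\eta|\le C(|\eta|+|Y\eta|)$ on $K$. Consequently, for some constant $C'$,
$$L|\eta|^2=2|Y\eta|^2+2\langle\eta,L\eta\rangle\ge-C'|\eta|^2\qquad\text{on }K .$$
On $S$ put $I(\theta)=\int_0^{2\pi}|\eta(\theta,\varphi)|^2\,d\varphi$. Integrating the last inequality in $\varphi$ and using (8), we get
$$\sin2\theta\;I'(\theta)\le C'I(\theta)\qquad(0<\theta\le\theta_1).$$
So the nonnegative function $I(\theta)(\tan\theta)^{-C'/2}$ is nonincreasing on $(0,\theta_1]$.

By (9), $|\eta|=O(\theta^{n-1})$ on $K$ for every $n$. Hence this nonincreasing function tends to $0$ as $\theta\to0^+$, and therefore $I=0$ on $(0,\theta_1]$.

As $\theta_1$ is arbitrary, $dv=0$ on the connected set $S\cap\{\theta\ge0\}$. Since $v=0$ where $\theta=0$, we conclude that $u=U$ on this set. This is the assertion for $x\ne0$. The case $x=0$ follows by continuity. ∎

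## 5. Proofs of the main results

**Proof of Theorem 1.** Let $\tau\in V_2^*$ be such that $J_\tau$ has operator norm $1$. We show that $J_\tau$ is an isometry.

The largest eigenvalue of $-J_\tau^2$ is $1$. Choose a unit vector $\nu$ with $J_\tau^2\nu=-\nu$, and put $z=M_\nu\tau$. Then $\tau(z)=1$, and $u(0,z)=2$ by Proposition 9.

Consider the set
$$\mathcal K=\{(\sigma,\omega)\in V_2^*\times V_1:\ |\omega|=|J_\sigma\omega|=1\}.$$
It contains $(\tau,\nu)$. It is compact, because $J_\sigma\omega\ne0$ whenever $\sigma$ and $\omega$ are nonzero. Let $\mu\ge1$ be the maximum of $\sigma(z)$ on $\mathcal K$. Every maximizer $(\sigma,\omega)$ has the following two properties.

(i) *For every unit vector $\omega'$ we have $|J_\sigma\omega'|\ge1$, and $J_\sigma^2\omega=-\omega$.* Indeed, $(\sigma/|J_\sigma\omega'|,\omega')\in\mathcal K$, so $\mu/|J_\sigma\omega'|\le\mu$. Thus $\omega$ minimizes the Rayleigh quotient of $-J_\sigma^2$, with minimum $1$, and so it is an eigenvector with eigenvalue $1$.

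(ii) *We have $z=\mu M_\omega\sigma$.* Indeed, $\sigma$ maximizes $\sigma'\mapsto\sigma'(z)$ on the ellipsoid $\{\sigma':\sigma'(M_\omega\sigma')=1\}$. By Lagrange multipliers, $z$ is a multiple of $M_\omega\sigma$. Applying $\sigma$ shows that the factor is $\mu$.

By (i), Proposition 9 applies to $(\sigma,\omega)$. By (ii) and homogeneity,
$$2=u(0,z)=\mu\,u(0,M_\omega\sigma)=2\mu .$$
So $\mu=1$, and $(\tau,\nu)$ is itself a maximizer. By (i), $|J_\tau\omega'|\ge1$ for all unit vectors $\omega'$. As $J_\tau$ has norm $1$, it is an isometry.

By scaling, every $J_\tau$ is a multiple of an isometry. Since $J_\tau$ is skew-symmetric,
$$J_\tau^2=-|\tau|^2\,\mathrm{Id},\qquad\text{where }|\tau|^2:=-\tfrac1m\operatorname{tr}(J_\tau^2).$$
The expression $|\tau|^2$ is a positive definite quadratic form on $V_2^*$. With the dual inner product on $V_2$, the group is of H-type.

Finally, let $x$ and $t$ be nonzero. Take $\nu=x/|x|$ and $\tau=\langle t/|t|,\cdot\,\rangle$. By polarization, $\langle J_\sigma\nu,J_\tau\nu\rangle=\langle\sigma,\tau\rangle$ for all $\sigma$, so (3) gives $M_\nu\tau=t/|t|$. Proposition 9 with $s=|t|$ yields
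$$N(x,t)^4=4u(x,t)^2=|x|^4+16|t|^2 .$$
By continuity this holds on all of $\mathbb G$. ∎

**Proof of Corollary 2.** The implication (a)⇒(b) is classical in the abelian case and is proved in [BT, Section 5] for H-type groups. The implication (b)⇒(c) is trivial, and (c)⇒(a) is Theorem 1.

By [T2, Theorem 1.1], (b) is equivalent to (e), and (b) implies that Folland's gauge satisfies the equation in (d) for every $p$.

It remains to prove (d)⇒(c). Where $\nabla N\ne0$, the equation $\mathcal L_pN_p=0$ reads $\sum_iX_i(N^{1-Q}|\nabla N|^{p-2}X_iN)=0$. Equivalently,
$$\mathcal LN+(p-2)\frac{\mathcal L_\infty N}{|\nabla N|^2}=(Q-1)\frac{|\nabla N|^2}{N}.$$
Subtracting these equations for two values of $p$ gives $\mathcal L_\infty N=0$. Where $\nabla N=0$, this holds trivially. ∎

## 6. The quantitative conjecture of [T1]

Conjecture 1.6 of [T1] asserts that Folland's gauge on a step-two group satisfies
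$$\sup_{t=0,\ x\neq0}|N\mathcal L_\infty N|\simeq\delta(\mathbb G)^2 .$$
Here $\delta(\mathbb G)$ is the H-type deviation, which vanishes exactly on H-type groups. This would have implied the step-two case of (b)⇒(a), but it is false.

Take the free step-two group $\mathbb R^m\oplus\Lambda^2\mathbb R^m$ with $m\ge3$. Its deviation is $\sqrt{(m-2)/m}>0$ by [T1, Example 3.6]. Folland's gauge is invariant under the automorphisms induced by $O(m)$, and under $g\mapsto g^{-1}$ [BLU, Ch. 5]. Hence $N(x,0)=c|x|$ and $N(x,t)=N(-x,t)=N(x,-t)$.

By (2), $\nabla N=cx/|x|$ on $\{t=0\}$. This field has constant length and is tangent to $\{t=0\}$. So $\mathcal L_\infty N=0$ on $\{t=0\}$, and the supremum above is zero.
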